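\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Dist}{\operatorname{Dist}}

\begin{document}

\title[Persistence in curvature-driven coarsening]{Persistence and statistical properties of\\ curvature-driven coarsening in the plane}
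\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colour the hexagons of a planar tiling by independent fair signs and let the interfaces move by curvature. We prove that this model of phase ordering has a persistence exponent: a given point keeps its phase up to time $t$ with probability $t^{-\theta+o(1)}$, where $5/96\le\theta<\infty$. The time average of the phase at a point converges in distribution, and the same exponent governs the mass of the limit law near $\pm1$. Both phenomena were predicted for two-dimensional coarsening in the 1990s.

We also determine the almost sure limit points of the time averages, in a functional form, and recover $\theta$ from the history of a single point.
\end{abstract}

\maketitle

\section{Introduction}

Let $u(x,t)=\pm1$ be the phase, at the point $x$ and time $t$, of a medium with two equivalent phases which is disordered at time zero. As the domains grow, an observer at $x$ sees longer and longer spells of each phase. Two basic summaries of this record are the \emph{mean magnetisation} and the \emph{persistence probability}
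\[
m_T\coloneqq\frac1T\int_0^T u(x,t)\,dt,\qquad
P_x(t)\coloneqq\PP\big(x\text{ stays in one phase throughout }[0,t]\big).
\]

In equilibrium, $m_T$ converges by the ergodic theorem. A coarsening system never reaches equilibrium, and simulations in~\cite{DBG94,Sta94} indicated that $P_x(t)\approx t^{-\theta}$ for a new \emph{persistence exponent} $\theta$. The resulting literature is surveyed in~\cite{BMS13}. For the zero-temperature Ising chain, $\theta=3/8$~\cite{DHP95}. For the sign of a random solution of the linear heat equation, the exponent exists~\cite{DM15} and equals $3/16$ in the plane~\cite{PS18}.

Much less is known about nonlinear coarsening in two dimensions, where interfaces move by their curvature~\cite{AC79}. Approximate theories~\cite{MS96}, a liquid crystal experiment~\cite{YPMS97} and simulations~\cite{Sta94,BCP14,TM26} give values near $0.2$. On the rigorous side, the persistence probability of the zero-temperature Ising model on $\mathbb Z^2$ tends to zero~\cite{NNS00}. We know of no proof that the exponent exists for either the spin dynamics or the curvature flow. We study three questions:
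\begin{itemize}
\item[(A)] Does $P_x(t)$ decay with a well-defined exponent $\theta$?
\item[(B)] Does $m_T$ have a limit law, and how is this law related to $\theta$?
\item[(C)] How does $m_T$ behave along a single realisation?
\end{itemize}
For~(B), the prediction of~\cite{DG98,DrG98,NT98} is a nondegenerate law whose density behaves like $(1-|z|)^{\theta-1}$ near $\pm1$. This is what happens for Lamperti's generalised arcsine law~\cite{Lam58}, which describes independent spells with tail exponent $\theta$; see~\cite{BBDG99}.

Our starting point is the work of Coates, Melbourne and Talebi~\cite{CMT24} on interval maps with several equally sticky neutral fixed points. Time averages of such maps diverge almost surely. These authors study them through their distributional limit, and then use the full support of that limit together with ergodicity to find all almost sure limit points. We apply this scheme to coarsening, with the two pure phases in the role of the fixed points and $\theta$ in the role of the tail exponent of the return time.

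The model is as follows. Give each hexagon of the regular tiling an independent fair sign. The boundaries between the two colours are disjoint closed curves. Round their corners by a fixed local rule, and move each of them by the curve shortening flow until it shrinks to a point and disappears. The regions between the curves keep their colours, and this defines $u(x,t)$. Details are in Section~\ref{sec:model}. This is the sharp interface description of a quench from infinite temperature, whose connection with critical percolation was brought out in~\cite{ABCS07}.

Our main result answers question~(A).

\begin{theorem}[Existence of the persistence exponent]\label{thm:1}
There exists $\theta\in[5/96,\infty)$ such that
\[
P_x(t)=t^{-\theta+o(1)}\quad\text{as $t\to\infty$, uniformly in $x\in\R^2$.}
\]
Moreover, for each $K>1$ the probability that $x$ stays in one phase throughout $[T,KT]$ converges as $T\to\infty$, and the limit is $\asymp K^{-\theta}$.
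\end{theorem}

By the ergodic theorem for lattice translations, the fraction of the plane that has never changed phase is therefore almost surely $t^{-\theta+o(1)}$.

For question~(B), say that a family of random variables converges \emph{strongly in distribution} if it converges in distribution, to the same limit, under every probability measure that is absolutely continuous with respect to $\PP$.

\begin{theorem}[Limit law for the mean magnetisation]\label{thm:2}
For every $x$, $m_T$ converges strongly in distribution to a symmetric random variable $Z$. The law of $Z$ does not depend on $x$, has support $[-1,1]$, and satisfies
\[
\PP(Z\ge1-\eps)=\eps^{\theta+o(1)}\quad\text{as }\eps\to0.
\]
\end{theorem}

The answer to~(C) shows that $\theta$ can be read off from one history. It is analogous to the theorem of Chung and Erd\H{o}s~\cite{CE52} on the time a simple random walk spends above zero.

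\begin{theorem}[Almost sure behaviour]\label{thm:3}
For every $x$, almost surely, the set of limit points of $m_T$ is $[-1,1]$ and
\[
\limsup_{T\to\infty}\frac{-\log(1-m_T)}{\log\log T}=\frac1\theta .
\]
\end{theorem}

\begin{remark}
We do not compute $\theta$, and we confirm the predicted singularity of the limit law only in the integrated form above. The proofs use that interfaces never merge, so they do not cover the Ising spin dynamics.
\end{remark}

\subsubsection*{Beyond renewal structure}
The maps in~\cite{CMT24} renew at each return to a fixed set. Coarsening has no such renewal times. The substitute is an exact screening property: a monochromatic circuit of radius about $R$ around $x$ hides its exterior from the observer until a time of order $R^2$, and hides its interior afterwards. Combined with the comparison principle, this makes persistence probabilities multiplicative across scales, up to constants. We pass from there to an exponent as is done for arm events in percolation~\cite{LSW02,SW01}.

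This last step needs the probability of persistence on $[T,KT]$ to converge. Convergence of the rescaled pattern in an integral sense would not suffice, since a thin finger sweeping across $x$ ends persistence while carrying almost no area. We show that in the limit the observer is only ever crossed by one smooth interface at a time, moving at nonzero speed. The proof uses the scaling limit of percolation loops~\cite{Smi01,CN06,CN07}, crossing estimates from~\cite{AB99}, a length bound of the kind introduced by Lauer~\cite{Lau13}, and the minimal annulus argument of~\cite{Per03,MT07}.

Section~\ref{sec:abstract} lists four hypotheses on the history of a point and states Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}, which are general versions of the results above. Their proofs occupy Section~\ref{sec:proofs}. The hypotheses and the bound $\theta\ge5/96$ are established for the coarsening model in Section~\ref{sec:example}. Appendix~\ref{sec:app} contains the deterministic estimates for the flow.

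\medskip
\noindent\textbf{Notation.}
We write $f\lesssim g$ if $f\le Cg$ for some constant $C$, and $f\asymp g$ if also $g\lesssim f$. The closed disc with centre $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. We set $A(x;r,R)=\{y:r\le|y-x|\le R\}$. The area of a set $D$ is $|D|$.

\section{Abstract statement of results}\label{sec:abstract}

\subsection{Histories driven by independent signs}

Let $\Lambda$ be a countable set and let $\PP$ be the completed uniform product measure on $\Omega=\{-1,1\}^\Lambda$, ordered coordinatewise. Harris's inequality~\cite{BR06} states that $\PP(F\cap F')\ge\PP(F)\PP(F')$ for increasing events $F,F'$. For a finite set $S\subset\Lambda$, let $\omega^S$ equal $\omega$ on $S$ and $+1$ elsewhere.

Let $\Omega_0\subset\Omega$ be an increasing set of full measure which is invariant under changing finitely many coordinates. In particular it contains every $\omega^S$. A \emph{history} is a jointly measurable family
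\[
\sigma_t:\Omega_0\to\{-1,0,1\},\qquad t\ge0.
\]
The value $0$ is used at moments when the observer lies on an interface. Put
\[
p(s,t)\coloneqq\PP(\sigma\equiv1\text{ on }[s,t]),\qquad
W_T(t)\coloneqq\frac1T\int_0^{Tt}\sigma_s\,ds,\qquad m_T\coloneqq W_T(1).
\]
Then $W_T$ belongs to the space $\cW$ of $1$-Lipschitz functions on $[0,\infty)$ vanishing at $0$. This space is compact for a metric $d$ inducing locally uniform convergence.

\subsection{Assumptions}

The first assumption says that the history is monotone and treats the two phases alike.
\begin{itemize}
\item[\textbf{H1}] Each $\sigma_t$ is an increasing function on $\Omega_0$, and $\sigma(-\omega)=-\sigma(\omega)$ for almost every $\omega$.
\end{itemize}
The second is the screening property.
\begin{itemize}
\item[\textbf{H2}] (a) There are $c\in(0,1)$ and $s_0\ge1$ with the following property. For $s_0\le s\le t$ there are a finite set $S=S(s,t)$ and an increasing event $G(s,t)$, determined by the coordinates in $S$ and of probability at least $c$, on which $\sigma(\omega)$ and $\sigma(\omega^S)$ agree throughout $[s,t]$. The sets $S(s,t)$ and $S(s',t')$ are disjoint if $s'\ge100t$.

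\noindent(b) If $\omega,\omega'\in\Omega_0$ differ in finitely many coordinates, then $\sigma_t(\omega)=\sigma_t(\omega')$ for all large $t$.
\end{itemize}
The third asks for a limit in which no change of phase is lost.
\begin{itemize}
\item[\textbf{H3}] $W_T$ converges in distribution to a random element $W$ of $\cW$, and for every $K>1$,
\[
\lim_{T\to\infty}p(T,KT)=q(K)\coloneqq\PP\big(W(K)-W(1)=K-1\big).
\]
\end{itemize}
The last says that every pattern of spells can occur.
\begin{itemize}
\item[\textbf{H4}] We have $p(0,t)>0$ for all $t$. If $v:(0,\infty)\to\{-1,1\}$ has finitely many jumps and $J\subset(0,\infty)$ is a compact set containing none of them, then
\[
\liminf_{T\to\infty}\PP\big(\sigma_{Tt}=v(t)\text{ for all }t\in J\big)>0.
\]
\end{itemize}

\begin{remark}\label{rem:unif}
The history may depend on a parameter, such as the point $x$. If the constants, lower bounds and limits in H2(a), H3 and H4 are uniform in the parameter, with the same $W$, then the proof of Theorem~\ref{thm:A} is uniform as well.
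\end{remark}

\subsection{Existence of the persistence exponent}

\begin{maintheorem}\label{thm:A}
Assume H1--H4. There exists $\theta\in(0,\infty)$ such that $q(K)\asymp K^{-\theta}$ for $K>1$, and $p(0,t)=t^{-\theta+o(1)}$ as $t\to\infty$.
\end{maintheorem}

\subsection{Distributional behaviour of the time averages}

\begin{maintheorem}\label{thm:B}
Assume H1--H4. Then $W_T$ converges to $W$ strongly in distribution. The law of $W$ is symmetric and has support $\cW$, and $\PP(W(1)\ge1-\eps)=\eps^{\theta+o(1)}$ as $\eps\to0$.
\end{maintheorem}

\subsection{Almost sure behaviour of the time averages}

\begin{maintheorem}\label{thm:C}
Assume H1--H4. Almost surely,
\begin{itemize}
\item[(a)] the set of limit points of $W_T$ as $T\to\infty$ is all of $\cW$;
\item[(b)] $\displaystyle\limsup_{T\to\infty}\frac{-\log(1-m_T)}{\log\log T}=\frac1\theta$.
\end{itemize}
\end{maintheorem}

\section{Proofs}\label{sec:proofs}

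We assume H1--H4 throughout this section.

\subsection{Decoupling of scales}

Call $F$ an \emph{increasing event of the window $[s,t]$} if it is determined by $\sigma|_{[s,t]}$ and is preserved when this function is increased. By H1, such an event is increasing in $\omega$.

\begin{lemma}\label{lem:dec}
Let $F$ be an increasing event of the window $[s,t]$, where $s\ge s_0$. There are events $F^-$ and $F^+$, determined by the coordinates in $S(s,t)$, such that $F^-\subset F\subset F^+$ up to null sets and $\PP(F^-)\ge c\,\PP(F^+)$.

Consequently, if $F_j$ is an increasing event of the window $[s_j,t_j]$, with $s_1\ge s_0$ and $s_{j+1}\ge100t_j$, then
\begin{equation}\label{eq:dec}
\PP(F_1\cap\dots\cap F_n)\le\prod_{j=1}^n c^{-1}\PP(F_j).
\end{equation}
\end{lemma}

\begin{proof}
Let $F^+=\{\omega:\omega^{S(s,t)}\in F\}$ and $F^-=F^+\cap G(s,t)$. The inclusions follow from H1 and H2(a), and the inequality from Harris's inequality. The events $F_j^+$ are independent and $\PP(F_j^+)\le c^{-1}\PP(F_j)$, which gives~\eqref{eq:dec}.
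\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{lemma}\label{lem:q}
There are $\theta\in(0,\infty)$ and $C_0\ge1$ such that $C_0^{-1}K^{-\theta}\le q(K)\le K^{-\theta}$ for all $K>1$.
\end{lemma}

\begin{proof}
By H4 with $v\equiv1$, the nonincreasing function $q$ is positive. Harris's inequality and H3 give $q(KK')\ge q(K)q(K')$. Apply~\eqref{eq:dec} to the windows $[T,KT]$ and $[100KT,100KK'T]$ and let $T\to\infty$. This gives
\[
q(100)\,q(KK')\le q(100KK')\le c^{-2}q(K)q(K').
\]
With $C_0=c^{-2}/q(100)$ it follows that $q(K)^n\le q(K^n)\le(C_0q(K))^n$. By Fekete's lemma, the limit $\theta=-\lim_{K\to\infty}\log q(K)/\log K$ exists and is finite. Taking $n$th roots yields the stated bounds.

To see that $\theta>0$, apply Lemma~\ref{lem:dec} to $F=\{\sigma\equiv1\text{ on }[s,2s]\}$. The event $\{\omega:-\omega\in F^-\}$ almost surely forces $\sigma\equiv-1$ on $[s,2s]$. For large $s$ it has probability at least $c'=c\,q(2)/2$. These events are independent for $s=200^jT$, $0\le j<n$. Hence $q(200^n)\le(1-c')^n$.
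\end{proof}

The next estimate is used in all three theorems. It shows that spending nearly all of the time in one phase costs about as much as never leaving it.

\begin{proposition}\label{prop:main}
For each $\eta\in(0,\theta)$ there exists $C$ such that, for all $T\ge1$ and $\eps\in[1/T,1]$,
\[
C^{-1}\eps^{\theta+\eta}\le p(\eps T,T)\le\PP(m_T\ge1-2\eps)\le C\eps^{\theta-\eta}.
\]
\end{proposition}

\begin{proof}
The middle inequality is immediate.

For the first, choose $K$ with $q(K)>K^{-\theta-\eta}$, and then $s_*\ge1$ such that $p(s,Ks)\ge K^{-\theta-\eta}$ for all $s\ge s_*$. The interval $[\eps T,T]$ is covered by $[0,s_*]$ and at most $1+\log_K(1/\eps)$ intervals $[s,Ks]$ with $s\ge s_*$. By Harris's inequality,
\[
p(\eps T,T)\ge p(0,s_*)\,(\eps/K)^{\theta+\eta}.
\]

For the last inequality, choose a new $K$ so large that $2c^{-1}K^{-\theta}\le(100K)^{-(\theta-\eta)}$. For $\delta>0$ let
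\[
F_\delta(s)=\Big\{\int_s^{Ks}(1-\sigma_t)\,dt\le\delta s\Big\}.
\]
This is an increasing event of the window $[s,Ks]$. By H3 and the Portmanteau theorem,
\[
\limsup_{s\to\infty}\PP(F_\delta(s))\le\PP\big(W(K)-W(1)\ge K-1-\delta\big).
\]
The right side decreases to $q(K)\le K^{-\theta}$ as $\delta\to0$. So we can fix $\delta>0$ and $b\ge\max\{s_0,2/\delta\}$ such that $\PP(F_\delta(s))\le2K^{-\theta}$ for all $s\ge b$.

Put $s_j=b\eps T(100K)^{j-1}$, which is at least $b$ for $j\ge1$. Let $n\ge0$ be the number of $j\ge1$ with $Ks_j\le T$. Then $(100K)^n>1/(bK\eps)$. If $m_T\ge1-2\eps$, then $\int_0^T(1-\sigma_t)\,dt\le2\eps T\le\delta s_j$, so $F_\delta(s_j)$ occurs for each $j\le n$. By~\eqref{eq:dec},
\[
\PP(m_T\ge1-2\eps)\le(100K)^{-n(\theta-\eta)}\le(bK\eps)^{\theta-\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The claim about $q$ is Lemma~\ref{lem:q}. By Harris's inequality,
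\[
p(0,1)\,p(1,t)\le p(0,t)\le p(1,t).
\]
Now apply Proposition~\ref{prop:main} with $T=t$ and $\eps=1/t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{lemma}\label{lem:supp}
For all $w\in\cW$ and $\eps>0$, we have $\liminf_{T\to\infty}\PP(d(W_T,w)\le\eps)>0$.
\end{lemma}

\begin{proof}
Piecewise linear functions with slopes $\pm1$ and finitely many corners are dense in $\cW$, so we may suppose that $w$ is one of them. Apply H4 to $v=w'$ and a compact set $J$ which fills a long interval $[0,k]$ up to a set of small measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Symmetry follows from H1. Full support follows from Lemma~\ref{lem:supp} and the Portmanteau theorem. The latter and Proposition~\ref{prop:main} also give
\[
\PP(W(1)\ge1-2\eps)\ge C^{-1}\eps^{\theta+\eta},\qquad
\PP(W(1)>1-2\eps)\le C\eps^{\theta-\eta},
\]
and the tail estimate follows.

Suppose that $\lambda\ll\PP$ has a density depending on finitely many coordinates. Let $\tilde\omega$ be $\omega$ with these coordinates set to $+1$. Then $W_T(\tilde\omega)$ has the same law under $\lambda$ and $\PP$, and $d(W_T(\omega),W_T(\tilde\omega))\to0$ by H2(b). Thus $W_T$ converges in distribution to $W$ under $\lambda$. Every $\lambda\ll\PP$ is a limit of such measures in total variation, so the convergence is strong.
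\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

(a) This is the argument of~\cite[Theorem~A]{CMT24}, with Kolmogorov's zero-one law in place of ergodicity. Fix $w\in\cW$ and set $\varphi=\liminf_{T\to\infty}d(W_T,w)$. By H2(b), changing finitely many coordinates does not change $\varphi$, so $\varphi$ is almost surely constant. For each $\eps>0$, Lemma~\ref{lem:supp} gives
\[
\PP(\varphi\le\eps)\ge\limsup_{n\to\infty}\PP(d(W_n,w)\le\eps)>0.
\]
The constant is therefore $0$. Let $w$ range over a countable dense set, and note that the set of limit points is closed.

(b) Let $a>1/\theta$. By Proposition~\ref{prop:main} with $\eta$ small, $\sum_n\PP(m_{2^n}\ge1-2n^{-a})<\infty$. Since $T(1-m_T)$ is nondecreasing, almost surely $1-m_T\ge n^{-a}$ for all large $n$ and all $T\in[2^n,2^{n+1}]$. So the upper limit is at most $a$.

Now let $0<a<1/\theta$ and $T_n=\exp(n\log^2n)$, and set
\[
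F_n=\{\sigma\equiv1\text{ on }[n^{-a}T_n,T_n]\}.
\]
For large $n$ we have $(n+1)^{-a}T_{n+1}\ge100T_n$, so the events $F_n^-$ of Lemma~\ref{lem:dec} are independent. By Proposition~\ref{prop:main}, $\PP(F_n^-)\ge c\,\PP(F_n)\gtrsim1/n$. Hence almost surely $1-m_{T_n}\le2n^{-a}$ for infinitely many $n$. As $\log\log T_n\sim\log n$, the upper limit is at least $a$. \qed

\section{Curvature-driven coarsening}\label{sec:example}

\subsection{The model}\label{sec:model}

Tile the plane by regular hexagons of side $1$, and let $\Lambda\ni0$ be the lattice of centres. A configuration $\omega$ colours the hexagons. At each vertex, cut off the three adjacent corners along small congruent arcs which join the edges smoothly. Give these corners the majority colour of the three hexagons. The boundary between the colours is then a disjoint union of smooth curves, and the plus region increases with $\omega$.

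A \emph{circuit} is a simple closed polygon through the centres of successively adjacent hexagons of one colour, called its sign. Interfaces do not meet circuits. Let $\Omega_0$ be the set of configurations in which every disc is surrounded by a plus circuit. For $\omega\in\Omega_0$, each interface is a smooth Jordan curve, which we call a \emph{loop}. The sign of a loop is the colour just inside it. We orient loops with plus on the left, so the sign equals the winding number about interior points. Let $\cL$ be the set of all loops.

We use four facts about critical site percolation on the triangular lattice.
\begin{itemize}
\item[\textbf{P1}] (Russo--Seymour--Welsh; see~\cite{BR06}.) A round or square annulus of fixed shape and sufficiently large size contains a circuit of prescribed sign around its hole with probability bounded below. Hence $\PP(\Omega_0)=1$. Also, there is $a\in(0,1)$ such that an interface crosses $A(z;r,R)$ with probability $\lesssim(r/R)^{2a}$ for $1\le r\le R$.
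\item[\textbf{P2}] (\cite{AB99}; a consequence of P1 and the van den Berg--Kesten inequality.) The maximal number of interface arcs with disjoint interiors which cross $A(z;r,2r)$ has second moment bounded uniformly in $z$ and $r\ge1$.
\item[\textbf{P3}] (\cite[Theorem~1]{CN06}, together with~\cite{Smi01,CN07}.) Define the distance between two oriented loops as the infimum, over parametrisations, of their uniform distance in the spherical metric. Let $\Dist$ be the induced Hausdorff distance on closed sets of loops, which form a complete separable space. Then $L^{-1}\cL$ converges in distribution in this space as $L\to\infty$.
\item[\textbf{P4}] (\cite{LSW02}.) The cluster of the origin reaches distance $R$ with probability $R^{-5/48+o(1)}$.
\end{itemize}

We also recall the basic properties of the curve shortening flow $\partial_t\gamma=\partial_s^2\gamma$, where $s$ denotes arclength~\cite{GH86,Gra87}. Let $\gamma$ be a smooth Jordan curve with interior $D(\gamma)$.
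\begin{itemize}
\item[\textbf{F1}] The solution $\gamma_t$ is a smooth Jordan curve for $t<\tau(\gamma)\coloneqq|D(\gamma)|/2\pi$, and shrinks to a point as $t\to\tau(\gamma)$. Its interior $D_t(\gamma)$ has area $|D(\gamma)|-2\pi t$. On compact subintervals of $[0,\tau(\gamma))$ it depends continuously on $\gamma$ in the smooth topology.
\item[\textbf{F2}] Disjoint curves remain disjoint, so their nesting relations are preserved. A circle of radius $R$ has radius $\sqrt{R^2-2t}$ at time $t$.
\end{itemize}
We set $\gamma_t=D_t(\gamma)=\emptyset$ for $t\ge\tau(\gamma)$, and say that $\gamma$ \emph{encloses $x$ at time $t$} if $x\in D_t(\gamma)$.

Define $u(x,t)=0$ if $x\in\gamma_t$ for some loop $\gamma$. Otherwise let $u(x,t)$ be the sign of the innermost loop enclosing $x$ at time $t$, or $+1$ if there is no such loop. This makes sense because, by F2, the enclosing loops are nested. We consider the history $\sigma_t=u(x,t)$, for which $P_x(t)=2p(0,t)$.

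\subsection{Screening, monotonicity and patterns}

\begin{lemma}\label{lem:screen}
Let $\omega\in\Omega_0$.
\begin{itemize}
\item[(a)] Let $\cC$ be a circuit or loop of sign $\xi$ surrounding $B(x,R)$, where $R^2>2t$. If $x\in\gamma_t$ for a loop $\gamma$ inside $\cC$, then $u(x,t)=0$. Otherwise $u(x,t)=\xi(-1)^n$, where $n$ is the number of loops inside $\cC$ which enclose $x$ at time $t$.
\item[(b)] If a circuit lies in $B(x,R)$ and $R^2\le2t$, then $u(\cdot,t)$ does not depend on the colours inside the circuit.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Compare with the shrinking circle $\partial B(x,R)$. A loop that is not inside $\cC$ avoids $x$ at time $t$, and encloses it exactly when it surrounds or equals $\cC$. This proves the claim for $n=0$. If a loop encloses $x$ at time $t$, so does every loop surrounding it. Since signs alternate along consecutive nested loops, the claim follows for all $n$.

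(b) The loops inside the circuit have disappeared by time $t$. The other loops and their signs do not depend on the colours inside.
\end{proof}

\begin{proposition}\label{prop:H12}
Hypotheses H1 and H2 hold, uniformly in $x$.
\end{proposition}

\begin{proof}
For H2(a), take $S(s,t)=\Lambda\cap A(x;\frac12\sqrt s,4\sqrt t)$. Let $G(s,t)$ be the event that both $A(x;\frac12\sqrt s,\sqrt s)$ and $A(x;2\sqrt t,4\sqrt t)$ contain a plus circuit around $x$. The required properties follow from P1 and Lemma~\ref{lem:screen}. Hypothesis H2(b) follows from Lemma~\ref{lem:screen}(b).

If both $\omega$ and $-\omega$ lie in $\Omega_0$, then every disc is surrounded by a loop, and the symmetry in H1 is clear.

It remains to prove monotonicity. Let $\omega\le\omega'$ in $\Omega_0$ have fields $u$ and $u'$. By Lemma~\ref{lem:screen}(a), we may set both configurations to $+1$ outside a large plus circuit of $\omega$, so that there are finitely many loops. For small $\delta>0$, the $\delta$-neighbourhood of the minus region of $\omega$ is bounded by smooth curves parallel to the loops of $\omega$. These curves are disjoint from the loops of $\omega'$. Let $u^\delta$ be the field they generate. Off the curves, $u^\delta\le u'$ at time $0$.

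Consider the union of these two families of curves, and a point $y$ lying on none of them at time $t$. By F2, the set of curves enclosing $y$ at time $t$ is either empty or consists of one curve and all those surrounding it. The same set therefore encloses some point at time $0$. Hence $u^\delta(y,t)\le u'(y,t)$.

By F1 and F2, the region between a loop and its parallel curve has area $O(\delta)$ at all times. Letting $\delta\to0$ gives $u(\cdot,t)\le u'(\cdot,t)$ almost everywhere. Each field is locally constant off its interfaces and takes both signs near every interface point. So $u(x,t)=1$ implies $u'(x,t)=1$, and $u'(x,t)=-1$ implies $u(x,t)=-1$.
\end{proof}

\begin{proposition}\label{prop:H4}
Hypothesis H4 holds, uniformly in $x$.
\end{proposition}

\begin{proof}
If all hexagons in a large enough disc about $x$ are plus, then $\sigma\equiv1$ on $[0,t]$. Thus $p(0,t)$ is bounded below.

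Rescale space by $T^{-1/2}$ and time by $T^{-1}$, placing $x$ at the origin. Let $t_1<\dots<t_m$ be the jumps of $v$. Put $t_0=0$, fix $t_{m+1}>\max(J\cup\{t_m\})$, and let $r_i=\sqrt{2t_i}$. Let $\xi_j$ be the value of $v$ on $(t_j,t_{j+1})$. Choose $\eta>0$ so small that $|\sqrt{2t}-r_i|>\eta$ for all $t\in J$ and all $i$, and that the sets
\[
V_0=B_{r_1-\eta},\qquad V_j=A(0;r_j+\eta,r_{j+1}-\eta),\quad 1\le j\le m,
\]
have nonempty interior.

Take a square grid of mesh $\rho<\eta/10$, with $\rho$ small but independent of $T$. For each $j$ and each grid square $Q$ meeting $V_j$, require a circuit of sign $\xi_j$ which lies in $3Q$ and surrounds $2Q$. Here $kQ$ is the concentric square of side $k\rho$. Different $j$ involve disjoint sets of hexagons. By P1 and Harris's inequality, this event has probability bounded below for large $T$. Suppose that it occurs.

The circuits of two touching squares have overlapping interiors and neither surrounds the other, so they intersect. Hence the circuits for $V_j$ form a connected set $N_j$ of colour $\xi_j$. For small $\rho$, this set meets $V_j$ and has diameter greater than $5\rho$. Any loop meeting some $V_i$ lies inside one of the circuits. It has diameter less than $5\rho$, and for small $\rho$ it disappears before time $\min J$.

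Let $t\in J\cap(t_j,t_{j+1})$. Loops lying in the gaps between $V_0,\dots,V_j$ have also disappeared by time $t$. So all surviving loops started outside $B_{r_{j+1}-\eta}$. By F2 they avoid the origin at time $t$, and enclose it exactly when they surround this disc. These are also exactly the loops that surround a point of $N_j\cap V_j$ at time $0$, since a loop of diameter less than $5\rho$ cannot surround $N_j$. Therefore $\sigma_{Tt}=\xi_j=v(t)$.
\end{proof}

\subsection{Regularity of the initial loops}

For a closed curve $\gamma$, let $n_r(\gamma)$ be the maximal number of subarcs with disjoint interiors, each of diameter at least $r$. By cutting whenever the diameter reaches $r$, we can divide $\gamma$ into at most $n_r(\gamma)+1$ arcs of diameter at most $r$. In particular,
\begin{equation}\label{eq:nbhd}
|\{y:\operatorname{dist}(y,\gamma)\le r\}|\le4\pi r^2\big(n_r(\gamma)+1\big).
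\end{equation}

Put $\nu=2-a/2\in(1,2)$, with $a$ as in P1. Given a sequence $M=(M_k)_{k\ge1}$ of positive integers, call a rescaled loop configuration \emph{$M$-regular} if the following hold for every $k$.
\begin{itemize}
\item[\textbf{R1}] Some loop contained in $B_{M_k}$ surrounds $B_k$.
\item[\textbf{R2}] $\sum_\gamma n_r(\gamma)\le M_kr^{-\nu}$ for all $r\in(0,1]$, where the sum is over loops in $B_k$ of diameter at least $1/k$.
\item[\textbf{R3}] If two distinct nested loops in $B_k$ both enclose area at least $1/k$, then these areas differ by at least $1/M_k$.
\end{itemize}
Taking $r=1/k$ in R2 bounds the number of loops in the sum.

\begin{lemma}\label{lem:reg}
For each $\eps>0$ there exists $M$ such that $L^{-1}\cL$ is $M$-regular with probability at least $1-\eps$, for every $L\ge1$.
\end{lemma}

\begin{proof}
It suffices to fix $k$ and show that each condition holds with probability tending to $1$ as $M_k\to\infty$, uniformly in $L$. Implied constants may depend on $k$. For R1 this follows from P1, because nested circuits of opposite signs are separated by a loop.

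For R2, write $\Sigma_r$ for the sum. We claim that
\begin{equation}\label{eq:Sigma}
\E\,\Sigma_r\lesssim r^{a-2},\qquad 0<r\le1.
\end{equation}
Suppose first that $rL\ge10$. Cover $B_k$ by $O(r^{-2})$ discs $B(z,r/10)$. An arc of diameter at least $r$ which starts in such a disc crosses $A(z;r/10,r/5)$. If its loop has diameter at least $1/k$, then an interface joins the disc to distance $1/(3k)$ from $z$. The latter event has probability $O(r^{2a})$ by P1. Now P2 and the Cauchy--Schwarz inequality give~\eqref{eq:Sigma}.

If $rL<10$, use $n_r(\gamma)\le\len(\gamma)/r$. There are $O(L^2)$ hexagons in $B_k$. Each carries interface length $O(1/L)$, and meets a loop of diameter at least $1/k$ with probability $O(L^{-a})$. Hence $\E\,\Sigma_r\lesssim L^{1-a}/r\lesssim r^{a-2}$. This proves~\eqref{eq:Sigma}. Summing over dyadic $r$ gives $\E\sup_{r\le1}r^\nu\Sigma_r\lesssim1$, which settles R2.

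Condition R3 is trivial for bounded $L$, so we may take $L$ large. A loop enclosing area at least $1/k$ has diameter at least $1/k$. By~\eqref{eq:Sigma}, the expected number of such loops in $B_k$ is bounded. By R2 and~\eqref{eq:nbhd}, with probability close to $1$ each of them surrounds a disc of some small fixed radius $\rho$. By a union bound, it is therefore enough to prove the following. Fix a possible loop $\gamma$ surrounding a disc of radius $\rho$, and condition on its being a loop, say of sign plus. Then the probability that some loop $\beta$ inside $\gamma$ has $|D(\gamma)\setminus D(\beta)|<\zeta$ is small when $\zeta$ is small and $L$ is large, uniformly in $\gamma$.

Call a hexagon \emph{free} if it lies inside $\gamma$ and has no edge on $\gamma$. Under the conditioning, the free hexagons are independent and fair. Resample all the others to obtain an unconditioned configuration $\tilde\omega$. Choose an open disc $U\subset D(\gamma)$ of radius at least $\rho$ whose boundary touches $\gamma$ at a point $y$. For $s\le\rho/4$, let $y_s$ be the point at distance $1.5s$ from $y$ on the radius of $U$ ending at $y$. Let $E_s$ be the event that $\tilde\omega$ has plus circuits $\cC_1$ and $\cC_2$ around the holes of
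\[
A(y;1.4s,1.6s)\quad\text{and}\quad A(y_s;0.2s,0.4s),
\]
respectively.

Suppose that $E_s$ occurs and $Ls$ is large. Then $\cC_2$ consists of free hexagons. The circuit $\cC_1$ passes within $0.1s$ of $y_s$ and so meets $\cC_2$. It also meets $\gamma$. Follow it from $\cC_2$ to the first hexagon that is not free. This hexagon borders $\gamma$ from the inside, so it is plus in the original configuration and is surrounded by no loop inside $\gamma$. Thus no loop $\beta$ inside $\gamma$ crosses or surrounds $\cC_2$. So $D(\beta)$ lies either inside $\cC_2$ or outside it, and in both cases $|D(\gamma)\setminus D(\beta)|\ge\pi(0.2s)^2$.

For fixed $n$ and large $L$, the events $E_s$ with $s=4^{-j}\rho$, $1\le j\le n$, are independent. By P1 and Harris's inequality, their probabilities are bounded below by an absolute constant. Taking $n$ large completes the proof.
\end{proof}

\subsection{Convergence of the history}

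The next two lemmas are deterministic. Fix $K>1$. For a rescaled configuration $\cL_n$ with field $u_n$, define $Y_n(x)\in\cW\times\{0,1\}$ by
\[
Y_n(x)\coloneqq\Big(t\mapsto\int_0^tu_n(x,s)\,ds,\ \ \mathbf 1\{u_n(x,\cdot)\equiv1\text{ on }[1,K]\}\Big).
\]
Let $\cY$ be the set of pairs $(w,i)$ such that $i=\mathbf 1\{w(K)-w(1)=K-1\}$. The set $\cY$ is not closed, and the main task is to show that limits stay in it.

\begin{lemma}\label{lem:comp}
Every sequence of $M$-regular configurations has a subsequence with the following property. For almost every $x\in B_1$ there is $Y(x)\in\cY$ such that $Y_n(x_n)\to Y(x)$ whenever $x_n\to x$.
\end{lemma}

\begin{proof}
Fix an integer $k>K$. By R1, choose a loop $\gamma^{n,0}\subset B_{M_{4k}}$ surrounding $B_{4k}$. Let $\gamma^{n,1},\dots,\gamma^{n,m}$ be the loops inside it which survive beyond time $1/k$. Their number is bounded by R2. Pass to a subsequence along which $m$ and the sign $\xi$ of $\gamma^{n,0}$ are constant.

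By R2 and Lemma~\ref{lem:smooth}, we may also suppose that each flow $\gamma^{n,i}_t$, $1\le i\le m$, converges smoothly to a flow of Jordan curves $\gamma^i_t$, $0<t<\tau_i$, which shrinks to a point $y_i$. These limit curves are pairwise disjoint at each time. Otherwise two of them would coincide, by Lemma~\ref{lem:smooth}. The corresponding loops would then be nested, with areas differing by $o(1)$, contrary to R3.

Discard from $B_1$ the points $y_i$, the curves $\gamma^i_1$ and $\gamma^i_K$, and the critical values of the maps $(\phi,t)\mapsto\gamma^i_t(\phi)$. By Sard's theorem this removes a null set. Fix a remaining point $x$, and let $H$ be the set of times in $[1/k,k]$ at which some $\gamma^i_t$ passes through $x$. At each such time exactly one curve does so, and its normal speed at $x$ is nonzero. Since $x\ne y_i$, the passage times of $\gamma^i$ do not accumulate at $\tau_i$. So $H$ is finite, and $1,K\notin H$. The function
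\[
v(t)=\xi\,(-1)^{\#\{i\,:\,\gamma^i_t\text{ surrounds }x\}}
\]
is locally constant off $H$ and changes sign at each point of $H\cap(1/k,k)$.

Let $x_n\to x$. By Lemmas~\ref{lem:screen}(a) and~\ref{lem:smooth}, on each compact subset of $[1/k,k]\setminus H$ we have $u_n(x_n,\cdot)=v$ for large $n$. If $\int_1^Kv=K-1$, then $H\cap[1,K]=\emptyset$, and so $u_n(x_n,\cdot)\equiv1$ on $[1,K]$ for large $n$. If $\int_1^Kv<K-1$, then $u_n(x_n,\cdot)$ takes the value $-1$ in $[1,K]$ for large $n$. Times before $1/k$ contribute at most $1/k$ to the integral in $Y_n$. A diagonal argument in $k$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:uniq}
Let $\cL_n$ and $\cL_n'$ be $M$-regular, with $\Dist(\cL_n,\cL_n')\to0$. Then for every $t>0$,
\[
\int_{B_1}|u_n(x,t)-u_n'(x,t)|\,dx\to0.
\]
\end{lemma}

\begin{proof}
By R1 and F2 there is $R$ such that, in both configurations, the innermost loop enclosing any point of $B_1$ at time $t$ lies in $B_R$. Call a loop \emph{large} if it lies in $B_R$ and survives beyond time $t$. The number of large loops is bounded by R2.

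Each large loop $\gamma$ of either configuration has a partner $\gamma^*$ in the other, at Euclidean uniform distance less than $\eta_n$, where $\eta_n\to0$. Condition R2, with a fixed $k$, applies to both. By Lemmas~\ref{lem:area} and~\ref{lem:young},
\[
\sup_{s\ge0}|D_s(\gamma)\triangle D_s(\gamma^*)|\le\zeta_n,\qquad\text{where }\zeta_n\lesssim\eta_n^{2-\nu}\to0.
\]
By~\eqref{eq:nbhd}, for large $n$ some point of $D(\gamma)$ is further than $\eta_n$ from $\gamma$. The two loops have the same winding number about this point, and hence the same sign.

Remove from $B_1$ the interfaces at time $t$ and the sets $D_t(\gamma)\triangle D_t(\gamma^*)$ for all large loops $\gamma$. The removed area is $O(\zeta_n)$. For a remaining point $x$, let $\gamma\in\cL_n$ and $\beta\in\cL_n'$ be the innermost loops enclosing $x$ at time $t$. Their partners also enclose $x$ at time $t$, so $D(\beta)\subset D(\gamma^*)$ and $D(\gamma)\subset D(\beta^*)$. Therefore
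\[
|D(\beta)|\le|D(\gamma^*)|\le|D(\gamma)|+\zeta_n\le|D(\beta^*)|+\zeta_n\le|D(\beta)|+2\zeta_n.
\]
For large $n$, R3 forces $\beta=\gamma^*$. Hence $u_n(x,t)=u_n'(x,t)$.
\end{proof}

\begin{proposition}\label{prop:H3}
Hypothesis H3 holds uniformly in $x$, with a limit $W$ whose law does not depend on $x$.
\end{proposition}

\begin{proof}
Take any sequences $T_n\to\infty$ and $z_n\in\R^2$, and put $L_n=\sqrt{T_n}$. By P3 and Skorokhod's theorem, realise configurations $\cL_n$, distributed as $L_n^{-1}\cL$, so that they converge almost surely. Let $X$ be uniform in $B_1$ and independent of them. Let $X_n$ be a point of $L_n^{-1}(z_n+\Lambda)$ nearest to $X$. By parabolic scaling and lattice invariance, $\widehat Y_n\coloneqq Y_n(X_n)$ has the law of
\[
\big(W_{T_n},\ \mathbf 1\{\sigma\equiv1\text{ on }[T_n,KT_n]\}\big)
\]
for the history at $z_n$.

We claim that $\widehat Y_n$ is Cauchy in probability. Let $\Delta_{n,m}$ be the distance between $\widehat Y_n$ and $\widehat Y_m$, averaged over $X$. If the claim fails, there are $\eps>0$ and $n_j,m_j\to\infty$ with $\PP(\Delta_{n_j,m_j}>\eps)>3\eps$. Choose $M$ for this $\eps$ by Lemma~\ref{lem:reg}. With probability at least $\eps$, there are infinitely many $j$ for which $\Delta_{n_j,m_j}>\eps$ and both $\cL_{n_j}$ and $\cL_{m_j}$ are $M$-regular.

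Fix such an outcome for which $\cL_n$ converges. By Lemma~\ref{lem:comp}, along a subsequence of these $j$, both $\widehat Y_{n_j}$ and $\widehat Y_{m_j}$ converge to points of $\cY$ for almost every value of $X$. The limits are unchanged if $X_n$ is replaced by $X$. So by Lemma~\ref{lem:uniq} and Fubini's theorem, their first components agree for almost every $X$. In $\cY$ the first component determines the second. Hence $\Delta_{n_j,m_j}\to0$ along the subsequence, which is a contradiction.

Thus $\widehat Y_n$ converges in probability to some $\widehat Y$. Pass to an almost surely convergent subsequence. For any $\eps>0$ and the corresponding $M$, with probability at least $1-\eps$ infinitely many of its configurations are $M$-regular. By Lemma~\ref{lem:comp}, $\widehat Y\in\cY$ almost surely.

Interleaving two choices of $(T_n,z_n)$ shows that the law of $\widehat Y$ does not depend on the choice. Its first component is the required $W$. Convergence of the second component gives $p(T,KT)\to q(K)$.
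\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1}, \ref{thm:2} and~\ref{thm:3}]
By Propositions~\ref{prop:H12}, \ref{prop:H4} and~\ref{prop:H3}, we may apply Theorems~\ref{thm:A}--\ref{thm:C} and Remark~\ref{rem:unif}, with $Z=W(1)$. Only the bound $\theta\ge5/96$ remains.

Suppose that $u(0,\cdot)\equiv1$ on $[0,t]$, so that no loop passes through the origin up to time $t$. Let $\gamma$ be the innermost loop surrounding the origin, which is the outer boundary of its cluster. If $\tau(\gamma)\le t$, then at time $\tau(\gamma)$ the innermost loop enclosing the origin is the next one out, and its sign is $-1$. This is impossible, so $|D(\gamma)|>2\pi t$. The cluster therefore reaches distance $\sqrt{2t}-1$, and P4 gives $p(0,t)\le t^{-5/96+o(1)}$.
\end{proof}

\appendix
\section{Estimates for the curve shortening flow}\label{sec:app}

Throughout the appendix, $\nu\in(1,2)$ and $M\ge1$ are fixed numbers. We call a smooth Jordan curve $\gamma$ \emph{admissible} if $n_r(\gamma)\le Mr^{-\nu}$ for all $r\in(0,1]$. Curvature is denoted by $\kappa$.

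The first two lemmas are close to results of Lauer~\cite{Lau13}, who bounds the length at positive times in terms of the number of strip crossings.

\begin{lemma}\label{lem:length}
For every smooth Jordan curve $\gamma$, $r>0$ and $t<\tau(\gamma)$,
\[
\len(\gamma_t)\le r\int_{\gamma_t}|\kappa|\,ds+\frac\pi2\,r\,n_r(\gamma).
\]
\end{lemma}

\begin{proof}
For a unit vector $e$, the function $f=\gamma_t\cdot e$ solves $\partial_tf=\partial_s^2f$. For $j\in\mathbb Z$, let $c_j(t)$ be the largest even number of cyclically ordered points at which alternately $f<jr$ and $f>(j+1)r$. Then $c_j(t)\le c_j(0)$, by the classical lap number argument~\cite{Mat82}. Indeed, by the maximum principle each such point is joined to time $0$ by a path in $S^1\times[0,t]$ on which the same strict inequality holds. Paths of the two types are disjoint, so by planarity their endpoints at time $0$ alternate in the same way.

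Each crossing of a strip contains an arc of diameter at least $r$ whose interior lies in the open strip. Hence $\sum_jc_j(0)\le n_r(\gamma)$.

Suppose that $f(\cdot,t)$ has $k(e)<\infty$ critical points. They divide the curve into $k(e)$ monotone arcs. An arc on which $f$ changes by $h$ passes strictly across at least $h/r-2$ strips. So the total variation of $f(\cdot,t)$ is at most $r\,(n_r(\gamma)+2k(e))$. Integrate over a half circle of directions $e$. The total variation integrates to $2\len(\gamma_t)$, and $k(e)$ integrates to $\int|\kappa|\,ds$ by the area formula.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\gamma^n$ be admissible curves in a bounded set, with $\inf_n\tau(\gamma^n)>0$. Along a subsequence, $\tau(\gamma^n)\to\tau$ and the flows converge smoothly on compact subsets of $(0,\tau)$, up to parametrisation. The limit is a flow of Jordan curves $\gamma_t$ which shrinks to a point $y$ at time $\tau$. For each $\rho>0$ there is $\delta>0$ such that $\gamma^n_t\subset B(y,\rho)$ for all $t\ge\tau-\delta$ and all large $n$.

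If the flows of $\beta^n$ converge in the same way to $\beta_t$, and $\beta^n\cap\gamma^n=\emptyset$, then at each time $\beta_t$ and $\gamma_t$ are disjoint or equal.
\end{lemma}

\begin{proof}
Pass to a subsequence with $\tau(\gamma^n)\to\tau$. For $\gamma^n_t$, write $\ell$ for the length, $E=\int\kappa^2\,ds$ and $F=\int(\partial_s\kappa)^2\,ds$. Recall that $\ell'=-E$. By Lemma~\ref{lem:length},
\[
\ell\le r\sqrt{\ell E}+2Mr^{1-\nu}\qquad\text{for }r\le1.
\]
If $\ell\ge4M$, take $r=(4M/\ell)^{1/(\nu-1)}$. This gives $-\ell'\ge\ell/(4r^2)\gtrsim\ell^{1+2/(\nu-1)}$. So at each positive time, $\ell$ is bounded independently of $n$.

Fix $t_0\in(0,\tau/4)$. Since $\ell'=-E$, for each $n$ there is a time in $[t_0/2,t_0]$ at which $E$ is bounded by a constant independent of $n$. From $\ell E\ge4\pi^2$ we get
\[
\sup\kappa^2\le E/\ell+2\sqrt{EF}\le E^2+2\sqrt{EF},
\]
and hence
\[
E'=-2F+\int\kappa^4\,ds\le2E^3-F.
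\]
So $E$ stays bounded for a definite time, during which the integral of $F$ is bounded. It follows that $\sup|\kappa|$ is uniformly bounded at some times $t_n\in[t_0/2,2t_0]$. The short time estimates for $\partial_t\kappa=\partial_s^2\kappa+\kappa^3$~\cite{GH86} then bound $\kappa$ and all its derivatives on a later interval of definite length. Along a subsequence, the flows converge smoothly on some open interval $I\subset(0,3t_0)$ to a flow of immersed curves.

Suppose that two branches of the limit meet at a point $z$ at a time $t\in I$. They are limits of disjoint arcs, so they are tangent. Near $(z,t)$ they are ordered graphs solving $g_t=g_{xx}/(1+g_x^2)$. By the strong maximum principle, they coincide near $z$ at time $t$. Thus the limit curve is a covering of an embedded circle. Its turning number is $\pm1$, so it is embedded.

By F1, the smooth convergence extends from $I$ to all later times before extinction. The extinction time is $\tau$, because the areas converge. Now let $t_0\to0$ and take a diagonal subsequence. The statement about $B(y,\rho)$ follows from the convergence at time $\tau-\delta$ and F2.

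Finally, the same use of the strong maximum principle shows that $\beta_t\cap\gamma_t$ is open and closed in both curves.
\end{proof}

The next lemma adapts the minimal annulus argument of~\cite{Per03} and~\cite[Chapter~19]{MT07}. For a related monotonicity along families of solutions, see~\cite{ZOKA22}. The area of a map is always counted with multiplicity.

We use Douglas's theorem~\cite{Dou31}, \cite[Chapter~8]{DHS10} in the following form. Consider two disjoint oriented smooth Jordan curves in $\R^3$. Suppose that the infimum of the areas of annuli spanning them is less than the sum of the least areas of discs spanning each. Then the infimum is attained by a conformal harmonic map from a flat cylinder, which parametrises the two curves on its boundary. This map is smooth up to the boundary~\cite{Hil69}.

\begin{lemma}\label{lem:area}
If two smooth Jordan curves $\gamma$ and $\beta$ are joined by a Lipschitz homotopy of area $A$, then $|D_t(\gamma)\triangle D_t(\beta)|\le A$ for all $t\ge0$.
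\end{lemma}

\begin{proof}
Assume that $\tau(\gamma)\le\tau(\beta)$, and fix $h>0$. For $t<\tau(\gamma)$, let $\alpha(t)$ be the infimum of the areas of annuli spanning $\gamma_t\times\{0\}$ and $\beta_t\times\{h\}$, oriented as in the homotopy. The homotopy followed by a vertical cylinder shows that $\alpha(0)\le A+h\len(\beta)$. Two discs joined by a segment show that
\[
\alpha(t)\le\Sigma(t)\coloneqq|D_t(\gamma)|+|D_t(\beta)|.
\]
The two curves move by a smooth ambient isotopy, so $\alpha$ is continuous. We claim that at each $t$ the upper right derivative of $\alpha$ is nonpositive, and that $\alpha(t)\ge|D_t(\gamma)\triangle D_t(\beta)|$. Both claims are clear if $\alpha(t)=\Sigma(t)$, since $\Sigma$ decreases.

Otherwise, let $X(\phi,v)$, with $(\phi,v)\in S^1\times[0,l]$, be the minimiser given by Douglas's theorem. Its horizontal projection covers every point about which the two curves have different winding numbers. This proves the second claim.

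The third coordinate of $X$ is harmonic, so it equals $hv/l$. Hence $\lambda\coloneqq|X_\phi|=|X_v|$ is positive up to the boundary. Since $X_\phi-iX_v$ is holomorphic, $\log\lambda$ is subharmonic. On either boundary circle, the curvature vector $\vec\kappa$ of the boundary curve satisfies
\[
\langle\vec\kappa,X_v/\lambda\rangle\,ds
=\lambda^{-2}\langle X_{\phi\phi},X_v\rangle\,d\phi
=-\lambda^{-2}\langle X_{vv},X_v\rangle\,d\phi
=-\partial_v\log\lambda\,d\phi.
\]
Move $X$ by the ambient isotopy. As $X$ is minimal, the first variation of its area consists only of the boundary terms
\[
-\int_{v=l}\partial_v\log\lambda\,d\phi+\int_{v=0}\partial_v\log\lambda\,d\phi
=-\iint\Delta\log\lambda\;d\phi\,dv\le0.
\]
The moved surfaces are competitors at later times, so the first claim follows.

Thus $\alpha$ is nonincreasing, and letting $h\to0$ proves the lemma for $t<\tau(\gamma)$. For later times, $D_t(\gamma)$ is empty and $|D_t(\beta)|\le|D(\beta)|-|D(\gamma)|\le A$.
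\end{proof}

The last lemma uses the dyadic approximation familiar from Young integration~\cite{You36}.

\begin{lemma}\label{lem:young}
Two admissible curves with parametrisations at uniform distance less than $\eta\le1$ are joined by a Lipschitz homotopy of area at most $C_\nu M\eta^{2-\nu}$.
\end{lemma}

\begin{proof}
We may take the parametrisations $\gamma,\beta:S^1\to\R^2$ to be smooth. Note that if two Lipschitz curves $f,g$ agree outside an interval $J$, then the straight line homotopy between them has area at most
\[
\sup|f-g|\cdot\max\{\len(f|_J),\len(g|_J)\}.
\]

Let $r_k=2^{-k}\eta$. For each $j$, cut each curve into at most $2Mr_j^{-\nu}$ arcs of diameter at most $r_j$. Let $\Pi_k\subset S^1$ consist of the cut points of both curves for all $0\le j\le k$. Then $\#\Pi_k\le8Mr_k^{-\nu}$. Let $\gamma^{(k)}$ and $\beta^{(k)}$ be the piecewise affine interpolations at $\Pi_k$.

The polygons $\gamma^{(0)}$ and $\beta^{(0)}$ are within $\eta$ of each other and have length at most $\eta\,\#\Pi_0$. So they are joined by a homotopy of area at most $8M\eta^{2-\nu}$.

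Pass from $\gamma^{(k)}$ to $\gamma^{(k+1)}$ by inserting vertices one at a time. Each insertion costs area at most $2r_k^2$. The total over all $k$ is at most
\[
\sum_{k\ge0}16M\,r_k^2\,r_{k+1}^{-\nu}\lesssim M\eta^{2-\nu}.
\]
Finally, $\gamma^{(k)}$ is joined to $\gamma$ with area at most $r_k\len(\gamma)$, which is as small as we wish for large $k$. The same applies to $\beta$, and concatenating these homotopies proves the lemma.
\end{proof}

\end{document}
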